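# Genus two curves of analytic rank zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a positive proportion of the genus two curves over $\mathbb Q$ with a rational Weierstrass point have a nonzero central $L$-value and a Jacobian of rank zero. These curves satisfy the rank conjecture of Birch and Swinnerton-Dyer. The main step shows, under local hypotheses, that a paramodular abelian surface with at most three $3$-Selmer elements has $L(A,1)\ne0$ exactly when its $3$-Selmer group is trivial. The proof uses congruences between degree three theta series of quinary forms and cusp forms of half-integral weight.

## §1. Introduction.

In the 1960s, B. Birch and H. P. F. Swinnerton-Dyer conjectured that the rank of an elliptic curve is the order of vanishing of its $L$-function at $s=1$, and J. Tate extended the conjecture to abelian varieties. For an abelian surface $A$ over $\mathbb Q$ without extra endomorphisms, analytic information comes from the Paramodular Conjecture of A. Brumer and K. Kramer [BK]. It identifies $L(A,s)$ with the spinor $L$-function of a weight two paramodular newform that is not a Gritsenko lift; when this holds we call $A$ *paramodular*. C. Poor and D. Yuen [PY] found the first such forms of prime level. G. Boxer, F. Calegari, T. Gee and V. Pilloni [BCGP2] have proven that a positive proportion of genus two Jacobians are paramodular.

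We use these forms to prove the rank conjecture for a positive proportion of genus two curves. Let $\mathcal E$ be the set of smooth curves
$$C:\ y^2=x^5+c_2x^3+c_3x^2+c_4x+c_5,\qquad c_i\in\mathbb Z,$$
such that no prime $\ell$ has $\ell^{2i}\mid c_i$ for all $i$. Each genus two curve with a marked rational Weierstrass point occurs once in $\mathcal E$. The height of $C$ is $\max|c_i|^{1/i}$.

**1.1 Theorem.** *When $\mathcal E$ is ordered by height, the curves whose Jacobian $J$ satisfies*
$$L(J,1)\neq0,\qquad \operatorname{rank}J(\mathbb Q)=0,\qquad \text{Ш}(J)[3]=0$$
*have positive lower density.*

Theorem 1.1 rests on the following result. Admissibility, defined in 2.1, consists of a condition on the image of Galois, a condition at $3$, and a condition at the bad primes.

**1.2 Theorem.** *Let $A$ be an admissible paramodular abelian surface.*

1. *If $\mathrm{Sel}_3(A)=0$, then $L(A,1)\ne0$.*
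2. *If $\mathrm{Sel}_3(A)\cong\mathbb Z/3$, then $A$ has root number $-1$.*

For elliptic curves, the analogue of Theorem 1.1 is due to M. Bhargava and A. Shankar [BS], and we follow their counting argument. They combine the average size of the $3$-Selmer group with the parity theorem of T. and V. Dokchitser [DD] and the converse theorem of C. Skinner and E. Urban [SU2]. In genus two, the average was found by B. Romano and J. Thorne [RT]. Theorem 1.2 supplies the other two ingredients.

For regular Hodge–Tate weights, Selmer classes have been constructed from a central zero by Skinner and Urban [SU1], J. Bellaïche and G. Chenevier [BC], and X. Wan [Wa]. The weights of an abelian surface are not regular. The opposite implication, from nonvanishing to finiteness, is treated by D. Loeffler and S. Zerbes [LZ] under a smoothness hypothesis on the eigenvariety, and by N. Sweeting [Sw] in weight three. We do not use it.

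The method is as follows. We approximate the weight two form $3$-adically by eigenforms of high weight and transfer these to the orthogonal group of a definite quinary form. If $L(A,1)=0$, their theta series of degree two tend to zero, while their theta series of degree three do not. The latter are therefore congruent to cusp forms modulo high powers of $3$, and Ribet's method produces Selmer classes. For ternary forms, the link between central values and the boundary values of theta series appears in work of S. Böcherer and R. Schulze-Pillot [BSP]. For part (2) we first raise the level so as to kill the Selmer group, an idea used for elliptic curves by W. Zhang [Zh].

Section 3 constructs the congruent eigenforms, and section 4 studies their theta series. Section 5 produces Selmer classes, and section 6 brings in the central value. The Theorems are proven in section 7. The Appendix supplies the auxiliary quadratic twists.

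The density we obtain is small, and we do not prove the formula for the leading coefficient. Like [BCGP2], this article depends on Arthur's endoscopic classification and its extensions; see [BCGP2, §1.6] for the status of that work.

## §2. Notation.

We fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_3$. In sections 3 through 6, norms, limits and congruences are $3$-adic. The ring $\mathcal O$, with uniformizer $\varpi$, is the ring of integers of a sufficiently large finite extension of $\mathbb Q_3$. We write $\varepsilon$ for the cyclotomic character, $G_3$ for a decomposition group at $3$, and $u(a)$ for the unramified character of $G_3$ sending arithmetic Frobenius to $a$. The character of $\mathbb Q(\sqrt d)$ is $\chi_d$, and $\mathbb A_f^3$ denotes the finite adeles away from $3$.

**2.1 Definition.** A principally polarized abelian surface $A$ over $\mathbb Q$ is *admissible* if the following hold.

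1. The map $G_{\mathbb Q}\to\mathrm{GSp}_4(\mathbb F_3)$ given by $\bar V=A[3]$ is onto.
2. $A$ has good reduction at $3$, with Frobenius polynomial congruent to $x^2(x^2\pm x-1)$, and the connected–étale sequence of $A[3]$ does not split over $\mathbb Q_3$.
3. Each bad prime is of one of two kinds. At a prime of the *first kind*, $A$ is semistable of toric rank one, with geometric component group of order prime to $3$. At a prime of the *second kind*, a quadratic twist of $A$ has good reduction. There is at least one prime $\ell_0$ of the first kind.

Until section 7, $A$ is admissible and paramodular. Let $\alpha,\beta\in\mathcal O$ be its unit roots at $3$. Modulo $\varpi$, $\alpha$ has order $8$ and $\beta=\alpha^3$. Hence
$$\alpha^2,\ \beta^2,\ \alpha\beta,\ \alpha/\beta\not\equiv1. \tag{2.2}$$
Let $\pi(A)$ be the representation of $\mathrm{PGSp}_4=\mathrm{SO}(3,2)$ attached to $A$. It is generated by a holomorphic form $f$ of weight two, a quadratic twist of a paramodular newform of squarefree level.

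Let $(W,Q)$ be the positive definite quinary space of square determinant that is nonsplit at $\ell_0$ and at no other prime. Let $L\subset W_3$ be a unimodular lattice. We meet two types of local representation of $\mathrm{SO}_5$.

- *Type I* is induced from $(\chi z_1,\chi z_2)$, with $\chi^2=1$ and $z_i$ unramified and unitary.
- *Type II* is induced from $z\otimes\tau$ on $\mathrm{GL}_1\times\mathrm{SO}_3$. Here $z$ is unramified and unitary, and $\tau$ is an unramified twist of the Steinberg representation, or of the trivial representation if $\mathrm{SO}_3$ is compact.

These induced representations are irreducible and tempered. The representation $\pi(A)$ has type II at primes of the first kind and type I at the other primes. We use the following known results.

**(A)** If a parameter for a form of $\mathrm{SO}_5$ is cuspidal on $\mathrm{GL}_4$, each member of its global packet is automorphic with multiplicity one [Ar, Ish]. Regular algebraic essentially self-dual cusp forms on $\mathrm{GL}_n$ have pure Galois representations, compatible with the local Langlands correspondence and crystalline at $3$ when unramified there [BLGGT, §2.1].

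**(B)** Each cuspidal representation of $\mathrm{Mp}_{2j}$ has an Arthur parameter. If the parameter is generic, the representation has multiplicity one and its local components lie in the corresponding $L$-packets. If the parameter is cuspidal with root number $+1$, the product of the $\psi$-generic members of the local packets occurs [GI].

**(C)** A nonzero local big theta lift from an orthogonal group to $\mathrm{Mp}_{2j}$ has a unique irreducible quotient $\theta_j(\pi)$ [GT]. A tempered representation of $\mathrm{SO}(W_\ell)$ has exactly one extension $\pi$ to $\mathrm O(W_\ell)$ with $\theta_2(\pi)\ne0$. We call it the *preferred* extension; on it, $-1$ acts by the local root number times the Hasse invariant. The lift $\theta_2(\pi)$ is tempered, with the same parameter as $\pi$ [GS]. The lift $\theta_3(\pi)$ is the Langlands quotient of $|\cdot|^{1/2}\rtimes\theta_2(\pi)$ [AG]. Replacing $Q$ by $dQ$ twists the parameter of the lift by $\chi_d$.

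We normalize symplectic Galois representations to have multiplier $\varepsilon$. Satake parameters $z_i^{\pm1}$ at $\ell$ then correspond to Frobenius eigenvalues $\ell^{1/2}z_i^{\pm1}$.

## §3. Congruent Eigenforms.

Let $k\ge6$ be even and put $\nu=k-3$. A *congruent representation of weight $k$* is an automorphic representation $\pi$ of $\mathrm{SO}(W)$ such that:

- $\pi_\infty$ is the space of harmonic polynomials of degree $\nu$;
- every $\pi_\ell$ has type I or II, and $\pi_3$ is unramified;
- its Galois representation $V_\pi$ reduces to $\bar V$;
- its $T(3)$-eigenvalue $3^{k-3/2}\sum z_i^{\pm1}$ is congruent to $\alpha$.

The unit eigenvalue gives a $G_3$-stable line in $V_\pi$. The orthogonal complement of this line, modulo the line, is crystalline of weights $0,1$ with reducible reduction, and so is ordinary. Thus $V_\pi|G_3$ has a flag whose characters, starting with the subrepresentation, are
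$$\varepsilon^{k-1}u(\alpha_\pi)^{-1},\quad \varepsilon u(\beta_\pi)^{-1},\quad u(\beta_\pi),\quad \varepsilon^{2-k}u(\alpha_\pi). \tag{3.1}$$
Here $\alpha_\pi\equiv\alpha$ and $\beta_\pi\equiv\beta$, and the Satake parameters at $3$ are $z_1=3^{3/2-k}\alpha_\pi$ and $z_2=3^{-1/2}\beta_\pi$. The Tate module of $A$ has the same shape with $k=2$. In either case we write $V^+$ for the plane in the flag.

Choose a large good prime $r$ whose Frobenius polynomial on $\bar V$ is $(x^2+x-1)^2$. Then $r\equiv-1$ and no two eigenvalues have ratio $r$, so every lift of $\bar V$ is unramified at $r$. We use the following level structure.

- At primes of the first kind, take the paramodular group, or its special parahoric analogue in $\mathrm{SO}(W_{\ell_0})$.
- At primes of the second kind, take the hyperspecial group with the appropriate quadratic character.
- At $r$, take the pro-$r$ Iwahori group with a generic character of the finite unipotent group.

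This level is neat, and each local representation that occurs contributes one line. At $r$, this is multiplicity one for the Gelfand–Graev representation.

Let $M_k$ be the module of $\mathcal O$-integral Siegel cusp forms of weight $k$ and this level. We localize it at the maximal ideal $\mathfrak m$ given by $\bar V$ and $T(3)\equiv\alpha$. Let $M'_k$ be the corresponding module on $\mathrm{SO}(W)$. By Hida theory [Pi2], the rank of $M_k$ is bounded. For large weights $k\equiv k' \bmod 2\cdot3^n$, powers of the Hasse invariant identify $M_k/3^n$ with $M_{k'}/3^n$.

Let $f_\alpha$ be the component of $f$ on which $a(T)\mapsto a(3T)$ acts by $\alpha$. It is nonzero because $\pi(A)_3$ is an irreducible principal series. After a change of vector at $r$, a multiple of $f_\alpha$ lies in the limit of the $M_k$ as $k\to2$ in weight space. So $M_k\neq0$ for large $k$, and $M_k'\ne0$ by (A).

Call a good prime $q$ a *raising prime* if its Frobenius polynomial on $\bar V$ is $(x^2-1)(x^2+x-1)$.

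**3.2 Proposition.** *Let $k$ be large and even.*

1. *The $\mathfrak m$-torsion of $M_k/\varpi$ is one dimensional.*
2. *For each raising prime $q$, there is a congruent representation of weight $k$ that has type II and local root number $-1$ at $q$, and has the same inertial types and local root numbers as $\pi(A)$ elsewhere.*

*Proof.* We use Taylor–Wiles patching in the form due to Diamond [Di]; see [Pi1] for ordinary Siegel forms. Taylor–Wiles primes exist for the image $\mathrm{GSp}_4(\mathbb F_3)$ by [BCGP1, §7.5]. At each auxiliary level, the modules are free over the group ring of the diamond operators. For $M'_k$ this follows from neatness. For $M_k$ we first replace $k$ by a sufficiently congruent weight in which the higher cohomology of the sheaf of cusp forms vanishes, using Serre vanishing and [LS].

The local framed deformation conditions, with multiplier $\varepsilon$, are as follows. At a prime of the first kind, $\bar V$ is ramified, and we ask that inertia act through a group of transvections. At $r$ and at primes of the second kind, we take unramified lifts and their twists by the fixed quadratic character, respectively. These rings are formally smooth of relative dimension $10$. At $3$ we take lifts with a flag as in (3.1). By (2.2), the four root characters of the residual flag differ from $1$ and from $\varepsilon$. So this ring is formally smooth of relative dimension $10+4$.

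The patched ring $R_\infty$ is therefore regular. The patched modules are maximal Cohen–Macaulay, hence free, and they have rank one by (A). In particular the dual of $M_k$ is cyclic, which is (1).

For (2), let $M''_k$ be the analogue of $M'_k$ with paramodular level at $q$ and Atkin–Lehner eigenvalue $-1$. Both modules have perfect pairings for which the Hecke operators are self-adjoint. The same holds at Taylor–Wiles level: compose the natural pairing with the long Weyl element at the Taylor–Wiles primes and with a torus element at $r$. The lattice of harmonic polynomials need not be self-dual. However, $T(3)$ modulo $3$ factors through highest weight lines, so lattices with the same highest weight lines give the same localized module.

Let $i:M'_k\to M''_k$ be the difference of the two level raising operators of [RS], and let $i^*$ be its adjoint. In the notation of [RS],
$$i^*i=2\bigl(T_{1,0}+(q+1)(q^2+1)-(q+1)T_{0,1}\bigr)=2q\det(1-\mathrm{Frob}_q).$$
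The second equality follows from the eigenvalues $q^{3/2}(s_1+s_2)$ of $T_{0,1}$ and $q^2(s_1s_2+1)-1$ of $T_{1,0}$, where $s_i=z_i+z_i^{-1}$.

Patch $M'_k$, $M''_k$, $i$ and the pairings together, as in [Ma]. At $q$ we now use the reduced flat ring of lifts with unipotent inertia. It is equidimensional [BG], and the unramified lifts form one component.

Suppose $M''_\infty$ is supported only on that component. Then $M'_\infty$ and $M''_\infty$ are self-dual and free of rank one over a regular ring, so $i^*i$ is a unit times a square. But $1$ is a simple residual eigenvalue of $\mathrm{Frob}_q$, so $\det(1-\mathrm{Frob}_q)$ is a regular parameter. This is a contradiction.

Hence the support contains another component, and $M''_k$ has an eigenform on it. That eigenform has two Frobenius eigenvalues of ratio $q$, so purity forces it to be ramified. It has type II at $q$, and its local root number is its Atkin–Lehner eigenvalue. At the other primes, the type and root number are determined by $\bar V$ and the level. At infinity the root number is $(-1)^k=1$. ∎

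**3.3 Corollary.** *There are eigenforms $f_n$ of the same level as $f$, with real Fourier coefficients and large weights $k_n\equiv2\bmod 2\cdot 3^n$, whose Fourier coefficients converge uniformly to those of $f_\alpha$. They transfer to congruent representations $\pi_n$, and the traces of $V_{\pi_n}$ converge uniformly to those of $V_3(A)$.*

*Proof.* In compatible bases of the $M_{k_n}$, the Hecke operators converge. So there are primitive eigenvectors, defined over extensions of bounded degree, whose eigenvalues tend to those of $f_\alpha$. A subsequence converges, and by 3.2(1) the limiting eigenspace is a line. A fixed Hecke operator at $r$ restores the level of $f$. Each resulting eigenline contains a real vector, and real algebraic numbers are dense in $\overline{\mathbb Q}_3$, so we may rescale as required. ∎

For $V=V_3(A)$ or $V_\pi$, and a finite set $S$ containing $3$ and the ramified primes, put
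$$H(V)=\ker\bigl(H^1(G_{\mathbb Q,S},V)\to H^1(\mathbb Q_3,V/V^+)\bigr).$$
Purity gives $H^1(\mathbb Q_\ell,V)=0$ for $\ell\ne3$, so $H(V)$ does not depend on $S$.

**3.4 Lemma.** *If $\mathrm{Sel}_3(A)=0$, then $H(V_3(A))=0$. If $\mathrm{Sel}_3(A)\cong\mathbb Z/3$, there is a raising prime $q$ such that $H(V_\pi)=0$ for $\pi$ as in 3.2(2).*

*Proof.* Let $V_0\subset V$ be a stable lattice. A nonzero class in $H(V)$ scales to a class $c\in H^1(V_0)$ with nonzero reduction $\bar c$.

For $\ell\ne3,q$, the group $H^1(I_\ell,V_0)$ is torsion free, so $\bar c$ is unramified. At $3$, the group $H^1(\mathbb Q_3,V_0/V_0^+)$ is torsion free, so $\bar c$ comes from $\bar V^+$. These are the local conditions defining $\mathrm{Sel}_3(A)$, because the Tamagawa numbers are prime to $3$ and $\alpha,\beta\not\equiv1$. The first assertion follows.

Now let $b$ generate $\mathrm{Sel}_3(A)$. The image of Galois contains $-1$, so $b$ restricts to a surjection $G_{\mathbb Q(\bar V)}\to\bar V$. By Chebotarev, there is a raising prime $q$ with $b_q\ne0$. The space $H^1(\mathbb Q_q,\bar V)$ is the sum of the unramified line $H^1(\mathbb F_3)$ and the line $H^1(\mathbb F_3(1))$, and these two lines pair perfectly.

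At $q$, the lattice $V_0$ is the sum of a module without cohomology and an extension of $\mathcal O$ by $\mathcal O(1)$. The class $c_q$ is torsion and $H^1(\mathbb Q_q,\mathcal O)$ is torsion free, so $\bar c_q$ lies on the second line. Global reciprocity gives $\langle b_q,\bar c_q\rangle=0$, whence $\bar c_q=0$. Then $\bar c$ is a multiple of $b$ that vanishes at $q$, so $\bar c=0$. ∎

## §4. Quinary Theta Series.

In this section and the next, $(\pi_n)$ is one of two sequences:

- the sequence of Corollary 3.3, with $V=V_3(A)$;
- a constant sequence $\pi$ from Proposition 3.2(2), with $V=V_\pi$.

In both cases the local types and root numbers are independent of $n$. At each $\ell\ne3$ the inducing characters converge, and their limits are unitary because $V$ is pure. Let $w$ be the global root number.

Fix a prime $s>3$ at which $V$ is unramified. We extend $\pi_n$ to $\mathrm O(W)$ by taking the preferred extension at every prime, except that we take the other extension at $s$ when $w=-1$. The Hasse invariant at $\ell_0$ cancels the sign $(-1)^\nu$ at infinity. So $-1\in\mathrm O(W)(\mathbb Q)$ acts trivially, and the extension is automorphic.

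A vector $\varphi\in\pi_n$ is viewed as a function on $\mathrm O(W)(\mathbb A_f)$, with values in harmonic polynomials, such that $\varphi(\gamma g)(\gamma x)=\varphi(g)(x)$ for rational $\gamma$. We only use vectors fixed by $\mathrm O(L)$. Let $\|\varphi\|$ be the largest absolute value of a coefficient of any $\varphi(g)$, written in a basis of $g_3L$. Translations away from $3$ preserve this norm.

**4.1 Lemma.** *We have $\|\varphi\|=\max|\varphi(g)(x)|$, over $g$ and over $x\in g_3L$ with $Q(x)$ a unit.*

*Proof.* Assume $\|\varphi\|=1$, and regard $\varphi$ as a function of the lattice at $3$. The operator $T(3)$ sends $\varphi$ to $\sum\varphi(L')(3x)$, summed over the Kneser neighbors $L'$ of $L$. Suppose $L'$ is defined by the isotropic vector $y$, and choose $y^*\in L$ with $(y,y^*)=1$. Then $3x\equiv(x,y)\,3y^*$ modulo $3L'$. Thus, up to a unit factor, we have a congruence of polynomials
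$$\varphi(L)(x)\equiv\sum_{L'}\varphi(L')(3y^*)\,(x,y)^\nu .$$
Hence some value of $\varphi$ is a unit. Since $\nu$ is odd, the same congruence shows that each $\varphi(L)$ reduces to a linear function on $L/3L$. The anisotropic vectors span $L/3L$, and the Lemma follows. ∎

Choose $\varphi_n\in\pi_n$ of norm one on the line of minimal level. Their coefficients lie in a fixed finite extension of $\mathbb Q_3$. As functions on the lattices $g_3L$ they are equicontinuous, so we may assume that they converge uniformly to a function $\varphi_\infty$. It is nonzero by Lemma 4.1.

**4.2 Lemma.** *The translates of $\varphi_\infty$ away from $3$ span the irreducible representation $\pi^{\lim}=\bigotimes_{\ell\ne3}\pi^{\lim}_\ell$ induced from the limiting characters. For a Hecke operator $h$ away from $3$, we have $h\varphi_\infty=0$ if and only if $\|h\varphi_n\|\to0$.*

*Proof.* The second assertion follows from Lemma 4.1. For the first, fix a level. The Hecke operators act on the invariants of the induced representations by matrices that are polynomial in the inducing characters. Choose operators $h_i$ carrying the minimal vector of $\pi^{\lim}$ to a basis of its invariants. If $h$ kills that vector, then $h\varphi_n=\sum\delta_{i,n}h_i\varphi_n$ with $\delta_{i,n}\to0$. So the span is a nonzero quotient of $\pi^{\lim}$. ∎

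The limit $\varphi_\infty$ need not be classical. However, its value at a fixed vector is a classical automorphic form on the stabilizer of that vector. This is the idea of the next proof.

**4.3 Proposition.** *There are $v\in\pi^{\lim}$, $g\in\mathrm O(W)(\mathbb A_f^3)$ and $x_1,x_2,x_3\in W\cap L$ with the following properties. The Gram matrix $T$ of the $x_i$ is unimodular at $3$, their orthogonal complement $P$ is anisotropic at $3$, and*
$$\int_{\mathrm O(P)(\mathbb Q)\backslash\mathrm O(P)(\mathbb A_f)}v(tg)(x_1)\,dt\ne0 .$$

*Proof.* Let $S_1$ consist of $2$, $s$ and the ramified primes other than $3$. We first choose local vectors.

For $\ell\in S_1$ with $\ell\ne s$, the representation $\theta_2(\pi_\ell^{\lim})$ is tempered, hence not of low rank [Li]. So it has a nondegenerate Fourier coefficient. This means that $\pi^{\lim}_\ell$ has a functional invariant under the orthogonal group of a nondegenerate ternary subspace. That subspace contains an anisotropic plane $P_\ell$, so there is a vector $v_\ell\ne0$ fixed by the compact group $\mathrm O(P_\ell)$.

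At $s$, choose orthogonal anisotropic planes $P_s,P'$ with different discriminants. The group $\mathrm O(P_s)\times\mathrm{SO}(P')$ acts freely on a dense open set of isotropic flags. Indeed, an element fixing a general isotropic line is trivial on $P'$. An element of $\mathrm O(P_s)$ preserving an isotropic plane fixes that plane pointwise, and a general such plane projects onto $P_s$. Therefore either extension of the principal series contains a vector $v_s\ne0$ that is fixed by $\mathrm O(P_s)$ and transforms under $\mathrm{SO}(P')$ by a character $\mu$ with $\mu^2\neq1$.

Let $v$ have these components and be spherical elsewhere. By Lemma 4.1, $v(g)(x_1)\ne0$ for some $g$ with $g_3=1$ and some $x_1\in L$ with $Q(x_1)$ a unit. By weak approximation, we may take $x_1$ rational and close, at each $\ell\in S_1$, to an anisotropic vector orthogonal to $g_\ell P_\ell$. At $s$ we take that vector orthogonal to $g_sP'$ as well. Then $W_1=x_1^\perp$ has nonsquare discriminant, and
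$$F(t)=v(tg)(x_1)$$
is a nonzero classical automorphic form on $\mathrm O(W_1)$, trivial at infinity.

At every prime $\ell$, the form $F$ is fixed by the orthogonal group of an anisotropic plane in $W_{1,\ell}$. For $\ell\in S_1$ this holds by construction. For $\ell\notin S_1$, the vector $x_1$ is orthogonal to a unimodular ternary sublattice of the relevant lattice, and that sublattice contains a unimodular anisotropic plane. Consequently each irreducible constituent $\tau$ of $F$ has nonzero local theta lifts to $\mathrm{Sp}_4$ at all places.

Since $\mu^2\ne1$, the constituent $\tau$ is nontrivial on the spinor kernel. It therefore comes from a cuspidal Hilbert eigenform over a real quadratic field. It is tempered, and its standard $L$-function is a twisted Asai $L$-function, which does not vanish at $1$ or at $2$. Under these local and global conditions, the global theta lift of $\tau$ to $\mathrm{Sp}_4$ is nonzero [Ta, Theorem 1.1]. By strong multiplicity one on $\mathrm{GL}_4$, some combination of translates of $F$ away from $3$ is a nonzero pure tensor in one such $\tau$.

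It remains to control the prime $3$. Let $L_1=L\cap W_{1,3}$. Let $\Omega\subset L_1^2$ be the set of pairs that span a unimodular lattice with anisotropic complement. Such a pair lies in only one unimodular lattice of $W_{1,3}$, so $t\Omega$ meets $\Omega$ only for $t\in\mathrm O(L_1)$. The local doubling integral of $1_\Omega$ against the spherical vector is therefore positive, and $1_\Omega$ has nonzero image in $\theta_2(\tau_3)$.

By (C), the global lift is then nonzero for a Schwartz function with component $1_\Omega$ at $3$ and the Gaussian at infinity. Each of its Fourier coefficients is a combination of periods of the stated form, so one such period is nonzero. ∎

Let $F$ be a holomorphic form on $\mathrm{Mp}_{2j}$ of weight $\mathrm{Sym}^\nu\otimes\det^\kappa$ and of level $\Gamma_0(3)$ at $3$. For $g\in\mathrm{Mp}_{2j}(\mathbb A_f^3)$, let $a(T,g;F)$ be the Fourier coefficients of the translate of $F$ by $g$. They are polynomials of degree $\nu$ in $\xi\in\mathbb C^j$. Let $\|F\|$ be the supremum of the absolute values of all their coefficients. We define $\|F-G\|$ in the same way even when $F$ and $G$ have different $\kappa$.

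For $x\in L^j$, let $\Phi^\flat(x)$ be the number of isotropic planes in $L/3L$ whose pairing with the span of $x$ has rank two. Put $\Phi^\flat=0$ off $L^j$. This function is invariant under $\mathrm O(L)$ and $\Gamma_0(3)$. For $j=2,3$ and a Schwartz function $\Phi$ away from $3$, define
$$\Theta_j(\varphi,\Phi)(Z)(\xi)=\int\sum_{x\in W^j}(\Phi\otimes\Phi^\flat)(g^{-1}x)\,\varphi(g)(x\xi)\,e^{2\pi i\operatorname{tr}Q(x)Z}\,dg .$$
The integral, over $\mathrm O(W)(\mathbb Q)\backslash\mathrm O(W)(\mathbb A_f)$, is a finite sum. The series has weight $\mathrm{Sym}^\nu\otimes\det^{5/2}$. For $\varphi$ of fixed level, $\|\Theta_j(\varphi,\Phi)\|\le C_\Phi\|\varphi\|$.

In degree three, let $U$ be the local Hecke operator $U(9)$. It commutes with translations away from $3$. We normalize it so that, on theta series, it replaces $\Phi^\flat(x)\varphi(x\xi)$ by $\Phi^\flat(3x)\varphi(3x\xi)$ for $Q(x)$ integral at $3$. Up to a root of unity and a translation away from $3$, it is $a(T)\mapsto a(9T)$. So it has norm at most one. Let
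$$e=\lim_{i}\,\bigl(1-(U-\alpha\beta)^{i!}\bigr)$$
be the projector onto the part where $U\equiv\alpha\beta$.

**4.4 Proposition.** *There are $h$ and $\Phi$ such that $\|e\,\Theta_3(h\varphi_n,\Phi)\|$ does not tend to zero.*

*Proof.* Take $v=h\varphi_\infty$, $x$ and $T$ from Proposition 4.3. The orbit of $x$ is closed, so we can choose $\Phi$ to isolate the translate $g$. Let $J_n$ be the corresponding period of $h\varphi_n$. Then $J_n$ has a nonzero limit.

We compute the $T$-th coefficient of $U^i\Theta_3$ for $i\ge1$. Let $L'$ be a unimodular lattice in relative position $(a,b)$ to $L$, with $a\geq b\geq 0$. Since $P$ is anisotropic modulo $3$, the span of $x$ pairs with rank two against every isotropic plane in $L/3L$. Hence $3^ix$ lies in $L'$ exactly when $a\le i$. Its span modulo $3L'$ is then isotropic, and its dimension is the number of entries of $(a,b)$ equal to $i$. So only $(a,b)=(i,i)$ contributes, and there $\Phi^\flat$ takes the value $27$.

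At $\xi=(1,0,0)$, the coefficient is therefore a fixed nonzero multiple of $\lambda_iJ_n$. Here $\lambda_i$ is $3^{i\nu}$ times the eigenvalue of the double coset of type $(i,i)$. Macdonald's formula gives
$$\lambda_i=\sum_{\pm,\pm} c(z_1^{\pm1},z_2^{\pm1})\bigl(3^{k-1}z_1^{\pm1}z_2^{\pm1}\bigr)^i,\qquad c(z_1,z_2)=\prod_{y\in\{z_1^2,\,z_2^2,\,z_1z_2\}}\frac{1-(3y)^{-1}}{1-y^{-1}} .$$
Of the four numbers $3^{k-1}z_1^{\pm1}z_2^{\pm1}$, the only unit is $3^{k-1}z_1z_2=\alpha_\pi\beta_\pi$. Its coefficient $c(z_1,z_2)$ is congruent to $1-\beta^{-2}$, which is a unit. So the corresponding coefficient of $e\Theta_3$ is bounded away from zero. ∎

## §5. Congruences and Selmer Groups.

We say that $(\pi_n)$ is *null in degree two* if $\|\Theta_2(h\varphi_n,\Phi)\|\to0$ for all $h$ and $\Phi$. When $w=-1$, all these theta series vanish, by our choice of extension at $s$.

**5.1 Theorem.** *If $(\pi_n)$ is null in degree two, then $H(V)\ne0$. In particular, $H(V)\ne0$ when $w=-1$.*

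The proof follows three Lemmas. Let $S_2$ be a finite set of primes, not containing $3$, that contains $S_1$ and all other primes where the data of Proposition 4.4 are ramified. For $\ell\in S_2$, let $t_\ell\in\{0,1\}$ be the rank of the monodromy operator of $V$. Call an irreducible representation of $\mathrm{Mp}_6(\mathbb Q_\ell)$ *excessive* if the monodromy of its parameter has rank greater than $t_\ell$.

**5.2 Lemma.** *Put $\Psi_n=\Theta_3(h\varphi_n,\Phi)$, as in Proposition 4.4. There is a Hecke operator $h'$ at the primes of $S_2\setminus\{s\}$ that kills every excessive representation at each of these primes, and such that $\|eh'\Psi_n\|$ does not tend to zero.*

*Proof.* Work with bounded sequences of Fourier expansions modulo null sequences. By Lemma 4.2, the class of $(e\Psi_n)$ lies in a nonzero quotient of the product of the big theta lifts of the $\pi^{\lim}_\ell$. By (C), that quotient maps onto the product of the $\sigma_\ell=\theta_3(\pi^{\lim}_\ell)$. After changing $h$ and $\Phi$ inside $S_2$, we may assume that the class has nonzero image there.

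Fix $\ell\neq s$ and a level. The excessive representations of this level are constituents of finitely many families $\mathrm{Ind}(\delta\otimes\eta)$. Here $\delta$ is a discrete series representation of a Levi subgroup, of monodromy rank greater than $t_\ell$, and $\eta$ runs over unramified characters.

We claim that $\sigma_\ell$ is not a constituent of any member of these families. Otherwise the parameters of $\delta\otimes\eta$ and $\sigma_\ell$ would have the same semisimplification, since this depends only on the cuspidal support ([Mo], transported by the theta correspondence of [GS]). The exponents $\frac12$ and $-\frac12$ each occur $t_\ell+1$ times in it, and the remaining exponents are $0$. Monodromy of rank $t_\ell+1$ then makes the parameter of $\delta\otimes\eta$ tempered. So $\sigma_\ell$ would be tempered, contrary to (C).

The Hecke algebra is finite over its center. By the Nullstellensatz, the ideal annihilating these families therefore acts nontrivially on $\sigma_\ell$. It then contains an element acting as the identity on the invariants of $\sigma_\ell$. Let $h'$ be the product of these elements. ∎

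**5.3 Lemma.** *Let $F$ have degree three and weight $\mathrm{Sym}^\nu\otimes\det^{5/2}$, with $\|F\|\le1$. Suppose that $a(T,g;F)\equiv0 \bmod 3^m$ for all singular $T$ and all $g$. For every sufficiently large and divisible $t$, there is a cusp form $G$ of weight $\mathrm{Sym}^\nu\otimes\det^{5/2+t}$ with $\|F-G\|\le3^{-m}$. Its level is $\Gamma(M)$, where $M$ is prime to $3$, divisible by $8$, and is otherwise any level of $F$ away from $3$.*

*Proof.* Let $\vartheta_i$ be the even theta constants. They have no common zero on the minimal compactification in odd characteristic. Indeed, they never all vanish at a principally polarized abelian variety, and at the boundary they restrict to the theta constants of lower degree. The ordinary locus modulo $3^m$ is affine. So on it we can write $1=\sum\vartheta_i^2y_i$, with sections $y_i$ of weight $-1$.

By the $q$-expansion principle, $F\vartheta_iy_i$ is a cuspidal section of integral weight on the ordinary locus modulo $3^m$. The direct image of the sheaf of cusp forms on the minimal compactification commutes with reduction [LS]. After multiplication by a large power of the Hasse invariant, the section therefore extends, and by Serre vanishing it lifts to a cusp form $G_i$. Take $G=\sum\vartheta_iG_i$. ∎

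**5.4 Lemma.** *Let $\sigma$ be a cuspidal representation of $\mathrm{Mp}_6$, unramified at $3$, holomorphic of weight $\mathrm{Sym}^\nu\otimes\det^{5/2+t}$ with $t$ large and divisible by $4$. Suppose that its Hecke polynomials reduce to those of $\bar V\oplus1\oplus\varepsilon$, and that $U$ has an eigenvalue congruent to $\alpha\beta$ on it. Then $\sigma$ has a six dimensional Galois representation $\rho_\sigma$, compatible with its local parameters, such that:*

1. *$\rho_\sigma$ has no one dimensional constituent;*
2. *$\rho_\sigma|G_3$ has a three dimensional subrepresentation with residual characters $\varepsilon u(\alpha)^{-1}$, $\varepsilon u(\beta)^{-1}$ and $1$.*

*Proof.* The infinitesimal character of $\sigma$ is $\lambda=(\nu+\frac32+t,\frac12+t,-\frac12+t)$. Its Arthur parameter has the same infinitesimal character, since it is defined in [GI] by a theta lift in the stable range. For large $t$, the only possible nongeneric summand is $\tau\boxtimes S_2$ with $\tau$ on $\mathrm{GL}_2$. That would make all residual constituents at most two dimensional, whereas $\bar V$ is irreducible.

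So the parameter is generic, and (A) and (B) give $\rho_\sigma$. It is pure of weight $-1$. A geometric character of $G_{\mathbb Q}$ has even weight, and (1) follows.

The eigenvalues of $U$ are among the numbers $3^{\sum\lambda_i}z_1^{\pm1}z_2^{\pm1}z_3^{\pm1}$. A unit eigenvalue $a$ makes the Newton and Hodge polygons of $\rho_\sigma|G_3$ meet at their midpoint. This gives a three dimensional subrepresentation of determinant $\varepsilon^{k+3t}u(a)^{-1}\equiv u(\alpha\beta)^{-1}$. Its residual characters are three of the six distinct characters
$$\varepsilon u(\alpha)^{-1},\quad\varepsilon u(\beta)^{-1},\quad\varepsilon,\quad 1,\quad u(\alpha),\quad u(\beta). \tag{5.5}$$
Since $\alpha$ has order $8$ and $\beta\equiv\alpha^3$, only two triples have the right product. One is the triple in (2), and the other is $1,u(\alpha),u(\beta)$. The second would give $\bar V$ a $G_3$-stable plane with characters $u(\alpha),u(\beta)$. That plane would split the connected–étale sequence, contrary to 2.1(2). ∎

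*Proof of Theorem 5.1.* Suppose $H(V)=0$. Put $S=S_2\cup\{3\}$ and $\Gamma=G_{\mathbb Q,S}$. Below, "bounded" means bounded independently of $n$.

*The congruence.* Pass to a subsequence on which $\|eh'\Psi_n\|$ is bounded below. After a change of basis in $\mathrm{GL}_3(\mathbb Z_{(3)})$, each singular coefficient of $\Psi_n$ is a coefficient of $\Theta_2(h\varphi_n,\Phi')$ for one of finitely many $\Phi'$. So the singular coefficients tend uniformly to zero. Lemma 5.3 gives cusp forms $G_n$ of fixed level with $\|\Psi_n-G_n\|\to0$. Outside $S$, the form $\Psi_n$ has the Hecke polynomials of $V_{\pi_n}\oplus1\oplus\varepsilon$.

Project $eh'G_n$ to the corresponding maximal ideal, and let $\Sigma$ be the set of cuspidal representations that occur in the result. Each $\sigma\in\Sigma$ satisfies the hypotheses of Lemma 5.4, and is not excessive at any $\ell\in S_2\setminus\{s\}$. Let $\mathbb T$ be the reduced local $\mathcal O$-algebra generated by the coefficients of the Hecke polynomials on $\Sigma$. An integral Hecke operator that kills $\Sigma$ has a small eigenvalue on $eh'\Psi_n$. So there is an ideal $I$ with
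$$\mathbb T/I=\mathcal O/\varpi^m,\qquad m\to\infty,$$
such that the characteristic polynomials of $\Gamma$ modulo $I$ are those of $V\oplus1\oplus\varepsilon$.

*The cocycle.* Let $R$ be the image of $\mathbb T[\Gamma]$ in $\prod_\Sigma\mathrm{End}(\rho_\sigma)$. It is a generalized matrix algebra with blocks $e_V,e_1,e_\varepsilon$ of sizes $4,1,1$. Every product that leaves a block and returns to it has entries in $I$; see [BC, Chapter 1] and [Ch].

The characters (5.5) are distinct, so we may choose the idempotents to be polynomials in a single element of $\mathcal O[G_3]$. Let $e^+$ be the idempotent belonging to the three characters in 5.4(2). Then $(1-e^+)ge^+=0$ for $g\in G_3$.

The $\mathbb T$-module $N=(1-e_1)Re_1$ is faithful by 5.4(1). The quotient $M=N/IN$ is an $R$-module killed by $e_1$. The map
$$c(g)=(1-e_1)ge_1$$
is a cocycle whose values generate $M$, and $c(G_3)\subset e^+M$.

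Suppose a $\Gamma$-homomorphism on $M$ carries $c$ to the coboundary of an element $b$ in a module killed by $e_1$. Evaluating at $e_1$ gives $b=0$, and so the homomorphism is zero. We apply this remark to the two quotients
$$M'=M/Re_\varepsilon M\cong V_0\otimes B',\qquad M''=M/Re_VM\cong B''(1),$$
where $B'$ and $B''$ are finite $\mathcal O$-modules with trivial action.

*The module $B'$ is bounded.* By the remark, the Pontryagin dual of $B'$ injects into
$$\ker\bigl(H^1(\Gamma,V/V_0)\to H^1(\mathbb Q_3,V/(V_0+V^+))\bigr).$$
This group is independent of $n$, and it is finite because $H(V)=0$.

*The module $B''$ has bounded exponent.* By Kummer theory, $c$ gives an element $\sum_{\ell\in S}\ell\otimes b_\ell$ of $\mathbb Z[1/S]^\times\otimes B''$.

Let $\ell\in S_2\setminus\{s\}$. Since the level is fixed, there is an inertia element $\gamma$, independent of $n$ and with nonzero image in $\mathbb Z_3(1)$, that is unipotent on $V$ and on every $\rho_\sigma$. Put $X=\gamma-1$. If $t_\ell=0$, then $X=0$ in $R$. If $t_\ell=1$, then $X$ has rank at most one in each $\rho_\sigma$. Its entries then satisfy
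$$X_{ij}X_{\varepsilon1}=X_{\varepsilon j}X_{i1}$$
for indices $i,j$ in the block $e_V$. The right side vanishes in $M''$. Some $X_{ij}$ has bounded valuation modulo $I$, since $X\ne0$ on $V$. In both cases $b_\ell$ has bounded order.

At $3$, the cocycle vanishes in $M''$, because $e^+e_\varepsilon=0$. Hence $b_3=0$ and $\sum\frac13\log_3(\ell)\,b_\ell=0$. Since $\log_3 s\ne0$, the element $b_s$ has bounded order too. By the remark, $B''$ has bounded exponent.

*Conclusion.* Let $\varpi^a$ kill $M'$ and $M''$, with $a$ bounded. Then $\varpi^{2a}e_\varepsilon M\subset e_\varepsilon Re_VRe_\varepsilon M=0$, and so $\varpi^{3a}M=0$.

The number $b$ of generators of $N$ is also bounded. Indeed, the radical of $R/\mathfrak m_{\mathbb T}R$ has cube zero, and modulo its square it is controlled by the finite groups $\mathrm{Ext}^1_\Gamma$ between $\bar V$, $1$ and $\varepsilon$. Since $N$ is faithful, its Fitting ideal is zero. Hence the Fitting ideal of $M$ over $\mathcal O/\varpi^m$ is zero. But that ideal contains $\varpi^{3ab}$. So $m\le3ab$, which contradicts $m\to\infty$. ∎

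## §6. Central Values.

In this section $A$ has root number $+1$ and $L(A,1)=0$, and $(\pi_n)$ is the sequence of Corollary 3.3. We show that it is null in degree two. We compare each central value with that of a quadratic twist, so that all periods cancel.

**6.1 Lemma.** *For every finite set $S$ of primes there is a squarefree $d>0$, a square at each prime of $S$, such that $L(\frac12,\pi_n\otimes\chi_d)\neq0$ for large $n$ and*
$$L(\tfrac12,\pi_n)\big/L(\tfrac12,\pi_n\otimes\chi_d)\longrightarrow0 .$$

*Proof.* Let $S_0$ consist of $2$, $3$ and the bad primes. Twisting by a quadratic character that is trivial at $S_0$ does not change the root number. So Proposition 8.1, applied to an imaginary twist, gives a squarefree $D<0$ that is a square at $S_0$ and has $L(A\otimes\chi_D,1)\ne0$. Enlarge $S$ to contain $S_0$ and the prime factors of $D$. By Proposition 8.1 again, choose $d$ with $L(A\otimes\chi_d,1)\ne0$.

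Let $b$ be the Bessel period for $\mathrm{diag}(1,-D)$ and the trivial character. Let $b'$ be the Bessel period for $\mathrm{diag}(1,-dD)$ and the genus character $\chi_d\circ\mathrm{Norm}$, translated at the places of $S$ by $\mathrm{diag}(1,\sqrt d)$. On holomorphic forms of a fixed level, we normalize both as finite sums of Fourier coefficients.

For a tempered cuspidal $\pi$, the theorem of Furusawa and Morimoto [FM, Theorem 1.2] expresses the square of a Bessel period as a central value times a product of normalized local integrals. The remaining factor depends on $\pi$ only through the Petersson norm and $L(1,\pi,\mathrm{Ad})$. The two central values here are
$$L(\tfrac12,\pi)L(\tfrac12,\pi\otimes\chi_D)\qquad\text{and}\qquad L(\tfrac12,\pi\otimes\chi_d)L(\tfrac12,\pi\otimes\chi_D).$$
At $S$ and at infinity, the local data for $b$ and $b'$ are conjugate, so the local integrals agree. Outside $S$, the normalized integrals of the spherical vector are nonzero constants independent of $\pi$ [DPSS, §2]. Hence, for a real form $F\in\pi$ of weight $k$ that is spherical outside $S$,
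$$b(F)^2\,L(\tfrac12,\pi\otimes\chi_d)=C\,d^{-k}\,b'(F)^2\,L(\tfrac12,\pi), \tag{6.2}$$
with $C\ne0$ independent of $\pi$ and $k$.

At the bad primes, $\pi(A)$ is generic and the torus is split, so the local Bessel integrals are not identically zero. The archimedean integral is nonzero, because $f$ has some nonzero Bessel period. So there is a real Hecke operator $h$ at the bad primes with $b'(hf)\ne0$. By (6.2), $b(hf)=0$.

By Andrianov's formula, in the form of [Su], passing from $f$ to $f_\alpha$ multiplies both periods by
$$(1-\alpha^{-1})^2\prod_{\alpha'\neq\alpha}(1-\alpha'/\alpha)^{-1}\ne0,$$
where $\alpha'$ runs over the other Frobenius roots at $3$. Thus $b(hf_n)\to0$, while $b'(hf_n)$ has a nonzero limit. In particular $L(\frac12,\pi_n\otimes\chi_d)\ne0$ for large $n$. Now apply (6.2) to $hf_n$, noting that $d$ is a $3$-adic unit. ∎

**6.3 Proposition.** *The sequence $(\pi_n)$ is null in degree two.*

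*Proof.* Given $h$ and $\Phi$, let $S$ contain $S_0$ and all primes where they are ramified. Take $d$ from Lemma 6.1. Let $\chi$ be the composite of $\chi_d$ with the spinor norm, extended trivially to $-1$. We compare $F_n=\Theta_2(h\varphi_n,\Phi)$ with the theta series $F_n'$ of $\chi\cdot h\varphi_n$ for the quadratic form $dQ$.

The Schwartz function for $F_n'$ is chosen as follows.

- At $S$ and at infinity, transport the data of $F_n$ by multiplication by $\sqrt d$.
- At primes outside $S$ that do not divide $d$, use the unramified function.
- At $\ell\mid d$, the lift of $\pi_\ell^{\lim}\otimes\chi$ for $dQ$ is the unramified representation $\theta_2(\pi_\ell^{\lim})$. Choose a real $\mathrm{Sp}_4(\mathbb Z_\ell)$-invariant function whose local doubling integral $Z_\ell$ against the twisted spherical vector is nonzero.

By the Cartan decomposition and Macdonald's formula, $Z_\ell$ is a rational function of the Satake parameters. It is regular at unitary parameters, since the integral converges near them. So $Z_\ell(\pi_n)$ has a nonzero limit.

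Both global lifts are cuspidal, since $\pi_n$ is tempered. They have the same local components, so by (B) they lie in the same space of automorphic forms. Their local vectors agree at $S$ and at infinity, and are spherical elsewhere. Hence $F_n=\lambda_nF'_n$, where $\lambda_n$ does not depend on the vectors chosen at $S$. Taking those vectors real shows that $\lambda_n$ is real.

The Rallis inner product formula [GQT] expresses each Petersson norm as the central value times the local doubling integrals. The integrals at $S$ cancel, and we obtain
$$\lambda_n^2=C\,d^{\,\nu_n}\,\frac{L(\frac12,\pi_n)}{L(\frac12,\pi_n\otimes\chi_d)}\prod_{\ell\mid d}Z_\ell(\pi_n)^{-1},\qquad \nu_n=k_n-3,$$
with $C$ independent of $n$. So $\lambda_n\to0$ by Lemma 6.1. The norms $\|F'_n\|$ are bounded, and therefore $\|F_n\|\to0$. ∎

## §7. Curves of genus two.

We now prove the Theorems of the Introduction.

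*Proof of Theorem 1.2.* Suppose $\mathrm{Sel}_3(A)=0$. Then $H(V_3(A))=0$ by Lemma 3.4. By Theorem 5.1, the root number is $+1$ and $(\pi_n)$ is not null in degree two. By Proposition 6.3, $L(A,1)\ne0$.

Suppose $\mathrm{Sel}_3(A)\cong\mathbb Z/3$. Lemma 3.4 and Proposition 3.2 give a congruent representation $\pi$ with $H(V_\pi)=0$ whose root number is opposite to that of $A$. By Theorem 5.1, applied to the constant sequence, $\pi$ has root number $+1$. So $A$ has root number $-1$. ∎

The proof of Theorem 1.1 uses three further results.

- A curve in $\mathcal E$ with surjective mod $3$ representation and good ordinary reduction at $2$ and $3$ is paramodular [BCGP2, Theorem B]. So are its quadratic twists.
- The average of $|\mathrm{Sel}_3(J)|$ is $4$ over $\mathcal E$, and over any subset of positive density defined by finitely many congruences [RT].
- Among monic integral quintics ordered by height, those whose discriminant is divisible by $\ell^2$ for some prime $\ell>Y$ have upper density tending to $0$ as $Y\to\infty$ [BSW]. Translating $x$ by integers gives the same statement for quintics with no $x^4$ term.

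*Proof of Theorem 1.1.* Let $\Delta$ be the discriminant of the quintic. We impose three congruence conditions.

At $2$, we require the equation to be close to a minimal equation for $y^2+(x^2+x)y=x^5+1$. This curve has good ordinary reduction.

At $3$, we require the quintic to be congruent to $x^5+x^2+x$. This polynomial is separable, and its Cartier–Manin matrix $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ has characteristic polynomial $x^2-x-1$. By Serre–Tate theory, the Jacobian has a principally polarized lift to $\mathbb Z_3$ whose $3$-torsion does not split. That lift is again the Jacobian of a curve with a rational Weierstrass point. We require our equation to be close to an equation for it.

At $73$, we require the quintic to be congruent to $x^5+1$. Then $\chi_{73}(\Delta)=\chi_{73}(5)=-1$.

Let $\mathcal F\subset\mathcal E$ be the set of curves that satisfy these conditions, have surjective mod $3$ representation, and have $\Delta$ squarefree away from $2$. The geometric monodromy of the family is $\mathrm{Sp}_4(\mathbb F_3)$, so by Hilbert irreducibility surjectivity fails only on a set of density zero. By [BSW], the density of $\mathcal F$ is the product of its local densities. This product is positive: the local densities are $1-O(\ell^{-2})$, and at each odd prime one of $x^5+1$ and $x^5-x$ is separable.

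Let $J$ be the Jacobian of a curve in $\mathcal F$. At each odd prime dividing $\Delta$, the model is regular with a single node. So the prime is of the first kind, and the conductor $N$ of $J$ is the odd part of $|\Delta|$. Since $\chi_{73}(-1)=\chi_{73}(2)=1$, we have $\chi_{73}(N)=-1$. In particular $N>1$. Thus $J$ and its twist $J'$ by $\chi_{73}$ are both admissible and paramodular. Their root numbers differ by the factor $\chi_{73}(N)=-1$.

Twisting replaces $c_i$ by $73^ic_i$. It maps $\mathcal F$ injectively into $\mathcal E$ and multiplies heights by $73$. Both $\mathcal F$ and its image lie in sets defined by finitely many congruences whose densities are arbitrarily close to their own. So by [RT], the upper average of $|\mathrm{Sel}_3(J)|+|\mathrm{Sel}_3(J')|$ over $\mathcal F$ is at most $8$.

By Theorem 1.2, the member of each pair with root number $-1$ has at least $3$ Selmer elements. The member with root number $+1$ has either $1$ or at least $9$. If a proportion $\theta$ of the pairs contains a member with trivial Selmer group, then in the limit
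$$3+\theta+9(1-\theta)\le8 ,$$
and so $\theta\ge\frac12$. A member with trivial Selmer group has rank zero and $\text{Ш}[3]=0$, and its central value is nonzero by Theorem 1.2(1). The pairs of height at most $X$ give curves of height at most $73X$, and these form a positive proportion of $\mathcal E$. ∎

## §8. Appendix: Quadratic twists.

We prove the auxiliary result used in Lemma 6.1. Its analogue for $\mathrm{GL}_2$ is a theorem of Waldspurger.

**8.1 Proposition.** *Let $\pi$ be a quadratic twist of $\pi(A)$ with root number $+1$, and let $S$ be a finite set of primes. There is $d>0$, a square at each prime of $S$, with $L(\frac12,\pi\otimes\chi_d)\ne0$.*

*Proof.* Enlarge $S$ to contain $2$ and the ramified primes. By (B), the $\psi$-generic members of the local packets of $\pi$ form a cuspidal representation $\sigma$ of $\mathrm{Mp}_4$.

We index the characters of the Siegel unipotent radical by quadratic forms $T$ on the Lagrangian plane. We say that $\sigma$ is *$d$-generic* if it has a Whittaker functional whose character restricts to a rank one form representing $d$. If $\sigma$ is globally $d$-generic, then $L(\frac12,\pi\otimes\chi_d)\ne0$ [GRS, Chapter 11]. The limit of discrete series $\sigma_\infty$ is $d$-generic only for $d>0$. So we assume that $\sigma$ is not globally $d$-generic for any $d$ that is a square at $S$, and derive a contradiction.

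*Local vectors.* Let $T_0=x^2-y^2$. Let $P$ be the Klingen parabolic fixing the line through $(1,1)$, and let $Z$ be the center of its unipotent radical.

For $\ell\in S$, the $Z$-coinvariants of $\sigma_\ell$ are the sections of a sheaf on the characters of that radical. The stalk at a nontrivial character is in turn a sheaf on the characters $d$ of the long simple root group. Take the sections supported on nontrivial characters and on nonzero squares $d$. They form a $P$-submodule, which is nonzero because $\sigma_\ell$ is $1$-generic. Its preimage $Y_\ell\subset\sigma_\ell$ is killed by all $P$-translates of the $d$-Whittaker functionals with $d$ a nonsquare.

The nondegenerate forms vanishing on $(1,1)$ make up one orbit, so $Y_\ell$ has a vector with nonzero image in the $T_0$-coinvariants of $\sigma_\ell$. Let $K_\ell\subset\mathrm{GL}_2(\mathbb Z_\ell)$ be a small principal congruence subgroup fixing this vector. Fourier projection then gives a nonzero $K_\ell$-invariant $v_\ell\in Y_\ell$ whose spectrum lies in $\Omega_\ell=K_\ell\cdot T_0$.

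Let $F$ run over the forms in $\sigma$ with components $v_\ell$ at $S$, and let $g$ be trivial at $S$. The Fourier coefficient $F_T(g)$ vanishes unless $T\in\Omega_\ell$ for all $\ell\in S$. It also vanishes when $T(1,1)=0$. Indeed, the constant term of $F$ along $Z$ is a sum of $P(\mathbb Q)$-translates of Whittaker coefficients, and each of these vanishes, either locally or by our assumption.

*An indefinite coefficient.* Some $F_T(1)$ with $T$ indefinite is nonzero. Otherwise, by weak approximation, the spectrum of $\sigma_\infty$ would avoid the indefinite forms. But a Weyl translate of its Whittaker functional is supported on the forms with $T_{11}=0$ and a fixed $T_{12}\ne0$, and these are indefinite.

After a rational change of basis lying in every $K_\ell$, we may assume $T=\mathrm{diag}(m,a)$. Here $m$ and $-a$ are squares of numbers close to $1$ at $S$, and $-a/m>0$.

*Fourier–Jacobi coefficients.* Form the Fourier–Jacobi coefficients $\phi$ of index $m$ of our forms $F$, using at $S$ the characteristic function of a small lattice. They are automorphic functions on $\mathrm{SL}_2$, and their span is stable under translations away from $S$. The $\psi_b$-coefficient of $\phi$ is an integral of $F_{\mathrm{diag}(m,b)}$ against the Schwartz function. Therefore:

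- each $\phi$ is cuspidal, since $\sigma$ is not $m$-generic;
- the $\psi_{-m}$-coefficient of every $\phi$ vanishes at the identity;
- the $\psi_a$-coefficient of some $\phi$ does not.

Let $\tau$ be a cuspidal representation of $\mathrm{SL}_2$ whose component $\phi_\tau$ contributes to this last coefficient. It is locally $\psi_{-m}$-generic at $S$ and at infinity, because $-a/m$ is a square there.

For $\ell\notin S$, the representation $\sigma_\ell$ is induced from a unitary principal series $\mu$ of the Siegel Levi subgroup. Only the open orbit of the Jacobi group contributes to its Fourier–Jacobi module. The Kirillov filtration of $\mu$ then gives that module a submodule compactly induced from $\psi_{-m}$. The quotient is filtered by two principal series with exponents in $\frac12+\mathbb Z$. These are irreducible, and so generic for every character. Hence the irreducible quotient $\tau_\ell$ is $\psi_{-m}$-generic.

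By multiplicity one for $\mathrm{SL}_2$ [Ra], $\tau$ is globally $\psi_{-m}$-generic, and it is the only such representation in its near equivalence class. The unramified Hecke operators therefore separate its contribution from the others. So the $\psi_{-m}$-coefficient vanishes on all translates of $\phi_\tau$ away from $S$. This forces the product over $S$ of the local $\psi_{-m}$-functionals to kill $\phi_\tau$.

At $S$, the $\psi_a$- and $\psi_{-m}$-functionals differ by a torus element in $\prod K_\ell$, and that element fixes $\phi$. Thus the $\psi_a$-coefficient of $\phi_\tau$ vanishes, a contradiction. ∎
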